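# Positive topological entropy for small solutions of the one-dimensional nonlinear Schrödinger equation

Claude

*Autonomous unpublished manuscript*

**Abstract.** *We study the completely resonant nonlinear Schrödinger equation on an interval, with Dirichlet boundary conditions and with no forcing, damping or external parameters. If the cubic and quintic terms are both present, every neighbourhood of zero in a space of analytic functions contains a compact invariant set of positive topological entropy. This set is obtained from exponentially large families of periodic solutions near a wave packet with five modes. Their coupling to the infinitely many other modes is controlled for all times by a renormalization scheme which discards itineraries instead of parameters.*

## 1. Introduction and set-up

The equation studied in this paper is
$$
iu_t+u_{xx}=\varphi(|u|^2)u,\qquad u(t,0)=u(t,\pi)=0, \tag{1.1}
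$$
where $\varphi$ is real analytic near the origin and
$$
\varphi(y)=\Phi y+\Psi y^2+O(y^3),\qquad \Phi\ne0,\quad \Psi\neq0. \tag{1.2}
$$
The signs of $\Phi$ and $\Psi$ are arbitrary. The model case is the cubic–quintic equation.

Much is known about regular motions of small amplitude. Kuksin and Pöschel [17] constructed quasi-periodic solutions. Gentile and Procesi [9] used the complete resonance of (1.1) to construct periodic wave packets with any number of modes. On the circle, infinite-dimensional invariant tori were found in [4] and full-dimensional ones in [5], and most small data are stable for long times [6, 3]. All these results hold equally for the integrable cubic equation, whose solutions in the defocusing case are all almost periodic [11]. We address the complementary question: does a non-integrable equation of the form (1.1) have chaotic motions?

Horseshoes are known for partial differential equations with forcing and damping [14, 18]. They are also known for Euler flows on specially constructed manifolds, which contain finite-dimensional invariant subsystems [19]. For autonomous dispersive equations, the closest results we know are those of Giuliani, Guardia, Martín and Pasquali [10] and of Baldi, Giuliani, Guardia and Haus [2]. These authors find symbolic dynamics in a truncated normal form and transfer it to the equation for a long but finite time. The infinite cascades of [8], in two dimensions, concern a different phenomenon, namely orbits which leave every bounded set.

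The obstacle to infinite times is that a chaotic motion has continuous spectrum. It therefore resonates with each of the infinitely many elliptic modes, and no choice of finitely many parameters removes these resonances.

We identify solutions with odd $2\pi$-periodic functions of $x$. We write $\langle v\rangle$ for the mean in $x$, and set
$$
\|v\|=\langle |v|^2\rangle^{1/2},\qquad |v|_a=\sum_{k\in\mathbb Z}|\hat v_k|e^{a|k|}.
$$
Let $A_a$ be the space of odd functions with $|v|_a<\infty$.

**Theorem 1.** *Assume (1.2) and let $a>0$. There are $c,\delta_0>0$ such that, for every $\delta\in(0,\delta_0)$, the ball $|u|_a\le\delta$ of $A_a$ contains a compact invariant set on which the flow of (1.1) has topological entropy at least $c\delta^3$.*

This follows from a result on periodic solutions.

**Theorem 2.** *Assume (1.2) and let $a>0$. There are $c,\delta_0>0$ such that, for every $\delta\in(0,\delta_0)$, there exist $\sigma>0$ and $T_n\to\infty$ with the following property. For every $n$, equation (1.1) has at least $\exp(c\delta^3T_n)$ solutions of period $2T_n$ satisfying*
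$$
u(-t)=\overline{u(t)},\qquad \sup_t|u(t)|_a\le\delta,
$$
*and any two of them satisfy $\sup_{0\le t\le T_n}\|u(t)-u'(t)\|\ge\sigma$.*

To deduce Theorem 1, apply Theorem 2 with $a+1$ in place of $a$, and take the closure in $A_a$ of the union of all the orbits. This set is compact and invariant, and on it the topologies of $A_a$ and $L^2$ agree. The definition of entropy by separated sets gives the bound.

By the variational principle, (1.1) has ergodic invariant probability measures of positive entropy, carried by arbitrarily small analytic solutions. Almost every solution for such a measure fails to be almost periodic. Both theorems hold on the circle too, by odd extension. Some assumption beyond $\Phi\ne0$ is necessary, as the cubic equation shows. We do not treat non-integrable equations with $\Phi\Psi=0$, and we do not claim that the invariant set is conjugate to a full shift.

The proof starts from many periodic solutions of the same period. The data through which a solution interacts with its past and future range over a set of small metric entropy. Hence a large subfamily has almost identical data. We concatenate $L$ of its members in an arbitrary order, and correct the result to an exact periodic solution. Resonances are avoided by choosing the prime number $L$. The procedure is then repeated, and the losses of entropy are summable.

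Concatenation with summable entropy loss is familiar in symbolic dynamics [13]. The high-frequency expansion below is of WKB type, and plays the role of the regularization step in [1]. The combination of Schur complements and Cartan-type estimates in Lemma 3 is an idea from the work of Bourgain, Goldstein and Schlag; see [7]. Sextic resonances were used by Grébert and Thomann [12] to produce periodic exchanges of energy.

## 2. High-frequency expansion

Write $\varphi=\sum\varphi_jy^j$. Fix $a_0\ge1$, and fix $\rho\in(0,1)$ with $\sum|\varphi_j|(4\rho)^{2j}\le1$. In Sections 2 and 3 all constants and largeness conditions depend only on $\varphi$ and $a_0$.

An *arc* of length $T\in2\pi\mathbb N$ and width $a\in[a_0,a_0+1]$ is a solution $u\in C([0,T],A_a)$ such that $|u(t)|_a\le\rho$ and $u(0),u(T)$ are real-valued. We always extend it, by $u(-t)=\overline{u(t)}$, to a solution of period $2T$.

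The complexified linearized equation, for pairs $H=(h,g)$ of odd $L^2$ functions, is
$$
ih_t+h_{xx}=Vh+Wg,\qquad -ig_t+g_{xx}=Vg+\overline Wh, \tag{2.1}
$$
where $V=\varphi(|u|^2)+\varphi'(|u|^2)|u|^2$ and $W=\varphi'(|u|^2)u^2$. It conserves the Hermitian form
$$
[H,H']=\langle h\overline{h'}\rangle-\langle g\overline{g'}\rangle .
$$
It is invariant under $(h,g)\mapsto(\bar g,\bar h)$ and under the reflection $(h,g)(t)\mapsto(g,h)(-t)$.

A *trial function* has finitely many jumps in time, and between them it solves (2.1), in the Duhamel sense, with a forcing in $L^1_tL^2_x$. Its *error* consists of the forcing and the jumps. Let $d(H)$ be the sum of their norms. For $|\lambda|=1$, let $\Gamma(u),\Gamma_\lambda(u)\in[1,\infty]$ be the least constants such that all trial functions satisfy
$$
\sup_{[0,T]}\|H\|\le\Gamma(u)\big(d(H)+\|h(0)-g(0)\|+\|h(T)-g(T)\|\big), \tag{2.2}
$$
$$
\sup_{[0,2T]}\|H\|\le\Gamma_\lambda(u)\big(d(H)+\|H(2T)-\lambda H(0)\|\big). \tag{2.3}
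$$
These definitions and the next lemma apply also when $u$ is only piecewise continuous.

**Lemma 1.** *A solution of (2.1) on $[t_0,t_1]$ is uniquely determined by its incoming data $(h(t_0),g(t_1))$, which are arbitrary. The scattering operator, which maps them to the outgoing data $(h(t_1),g(t_0))$, is unitary.*

*If $\Gamma(u)<\infty$, every error is attained by a unique trial function with $h=g$ at $t=0,T$. If $\Gamma_\lambda(u)<\infty$, the same holds with the condition $H(2T)=\lambda H(0)$.*

*Proof.* The first part is the classical Potapov–Ginzburg transform. The propagator and its adjoint preserve $[\cdot,\cdot]$. Hence its diagonal blocks and their adjoints are bounded below, so these blocks are invertible. Conservation of the form says that incoming and outgoing data have equal norms.

For the second part, subtract a solution of the Cauchy problem with the given error. It remains to prescribe the boundary terms for a solution of (2.1). As a function of the incoming data, these terms are given, up to a unitary factor, by $1-\mathcal U$ with $\mathcal U$ unitary. This operator is normal and bounded below, hence invertible. ∎

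We look for formal solutions $\chi_k(t)e^{ikx}\sum_{j\ge0}k^{-j}(p_j,q_j)(t,x)$ of (2.1), where
$$
\chi_k(t)=\exp\Big(-ik^2t-i\sum_{j\ge0} k^{-j}\int_0^t\nu_j\Big).
$$
We normalize by $p_0=1$, $q_0=q_1=0$, and $\langle p_j\rangle=0$ for $j\ge1$. This gives the recursion
$$
\begin{aligned}
\nu_j&=\langle Vp_j+Wq_j\rangle,\\
2i\partial_xp_{j+1}&=(V-i\partial_t-\partial_x^2)p_j+Wq_j-\textstyle\sum_{l}\nu_lp_{j-l},\\
2q_{j+1}&=2i\partial_xq_j+(\partial_x^2-i\partial_t-V)q_{j-1}-\overline Wp_{j-1}-\textstyle\sum_l\nu_lq_{j-1-l}.
\end{aligned} \tag{2.4}
$$

**Lemma 2.** *Let $u$ be an arc of width $a$ and put $m=\sup_t|u|_a^2$. Let $r\ge10$, $0<Y\le1/2$ and $D=C_0r^3Y^{-2}$, with $C_0$ large. Then, for $1\le j\le r$,*
$$
|p_j|_{a-Y},\ |q_j|_{a-Y}\le mD^j,\qquad |\nu_j|\le Cm^2D^j .
$$
*If both series are truncated at $j=r$, the resulting forcing is a finite sum $\chi_ke^{ikx}\sum_jk^{-j}R_j$, and*
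$$
\sum_j|k|^{-j}|R_j|_{a-Y}\le|k|^{-r/2}\qquad\text{for }|k|\ge D^4 .
$$

*Proof.* Put $s_0=2r+4$ and $X=Y^2/(4s_0^2)$. At a fixed time, and for $s\le s_0$, set
$$
N_s(v)=\sum_{2n+l\le s}\frac{X^nY^l}{n!\,l!}|\partial_t^n\partial_x^lv|_{a-Y}.
$$
This quantity is submultiplicative. The terms of $N_s(u)$ with $n=0$ add up to at most $|u|_a$. Using (1.1) in the other terms, we get
$$
N_s(u)\le|u|_a+\tfrac14N_s(u)+\tfrac14N_{s-2}(\varphi(|u|^2)u).
$$
By induction $N_s(u)\le2|u|_a$, so $N_s(V)$ and $N_s(W)$ are at most $Cm$.

The operators $\partial_t,\partial_x,\partial_x^2$ have norm at most $Cr^3Y^{-2}$ from $N_s$ to $N_{s-2}$. The mean and $\partial_x^{-1}$ do not increase $N_s$. Each sum in (2.4) has at most $r+1$ terms. The stated bounds follow by induction on $j$, in the norms $N_{s_0-2j}$.

After truncation, only the powers $k^{-j}$ with $r-1\le j\le2r$ remain, and their coefficients are at most $CD^{j+2}$. Their sum is at most $CD^2(D/|k|)^{r-1}\le|k|^{-r/2}$. ∎

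The functions $V,W$ are even in $x$ and are conjugated by $t\mapsto-t$. By uniqueness in (2.4), $\nu_j=0$ for odd $j$, $\nu_j(-t)=\overline{\nu_j(t)}$, and
$$
(p_j,q_j)(t,-x)=(-1)^j(p_j,q_j)(t,x)=\overline{(p_j,q_j)(-t,x)}.
$$
For $k\ge D^4$, subtract the truncated expression for $-k$ from that for $k$, and divide by $i\sqrt2$. This gives an odd trial function $E_k=\chi_kP_k$. Define $E_{-k}=\overline{\chi_k}P_{-k}$ by applying $(h,g)\mapsto(\bar g,\bar h)$. The functions $P_{\pm k}$ have period $2T$ and are real at $t\in T\mathbb Z$.

Let $e_k=\sqrt2\sin kx$, $f_k=(e_k,0)$ and $f_{-k}=(0,e_k)$. Then
$$
\|P_k-f_k\|\le CD/|k|\le C|k|^{-3/4}. \tag{2.5}
$$
These errors are square summable. Thus, for $K$ large, replacing $f_k$ by $P_k$ for $|k|>K$ gives a Riesz basis with uniform constants. Differentiating $\log[E_k,E_k]$ shows that $|\chi_k(t)|\asymp1$ as long as $|t|\,k^{-r/2}\le1$.

For $k$ larger than a fixed constant, take $Y=1/2$ and $r=\lfloor k^{1/13}\rfloor$. With this choice define the *multipliers* $\lambda_k=\chi_k(2T)$ and $\lambda_{-k}=\overline{\lambda_k}$. Let $c_j\in\mathbb R$ be the time average of $\nu_j$. For every fixed $J\ge1$,
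$$
\lambda_k=e^{-2iT\mu_k},\qquad \mu_k=\sum_{j<J}c_jk^{-j}+O_J(m^2k^{-J})\in\mathbb R. \tag{2.6}
$$
Indeed, Lemma 2 with a fixed $r$ controls the terms with $j<2J$, and $D/k\le k^{-3/4}$ controls the rest.

From (2.4), $2i\partial_xp_1=V-\langle V\rangle$ and $q_2=-\overline W/2$. An integration by parts then gives
$$
\nu_0=\langle V\rangle,\qquad \nu_2=\tfrac14\langle(V-\langle V\rangle)^2\rangle-\tfrac12\langle|W|^2\rangle+\tfrac i2\partial_t\langle p_1^2\rangle. \tag{2.7}
$$
Once time derivatives are eliminated by (1.1), each $\nu_j(t)$ is a function of $u(t)$ alone. It is Lipschitz on the ball $|u|_1\le\rho$.

Set $b=10^{-5}$ and $B=5/b$.

**Definition.** An arc of length $T$ is *regular* if the following hold, with $Q=T^B$.

* (R1) $\Gamma(u)\le\exp(T^b)$.
* (R2) There is a set of at most $T^4$ points such that $\Gamma_\lambda(u)\le\exp(T^b)$ whenever $\lambda$ is at distance greater than $Q^{-10}$ from this set and from all the multipliers.
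* (R3) $|c_2|\ge T^{-2}$.

The proof of Theorem 2 has two steps, carried out in Sections 3 and 4 respectively.

**Proposition 1.** *Let $T$ be large. Let $\mathcal F$ be a finite nonempty family of regular arcs of length $T$ and width $a$, with $|u(t)|_a\le\rho/2$. Suppose $a'=a-2/\log T\ge a_0$. Then there are a prime $L\in[Q,2Q]$ and a subfamily $\mathcal G$ with*
$$
\#\mathcal G\ge\exp(-T^{120b})\,\#\mathcal F
$$
*which have the following property. For every $(u_0,\dots,u_{L-1})\in\mathcal G^L$ there is a regular arc $u$, of length $LT$ and width $a'$, such that*
$$
|u(t)-u_l(t)|_{a'}\le T^{-2}\qquad\text{for }lT\le t\le(l+1)T,\quad 0\le l<L .
$$

**Proposition 2.** *Suppose $|\Psi|/\Phi^2$ exceeds a suitable absolute constant. There is $c>0$ such that, for every small $\delta$, there exist $T\ge1/\delta$ with $c\delta^3T\ge4T^{120b}$ and at least $\exp(c\delta^3T)$ regular arcs of length $T$ and width $a_0+1$. They satisfy $|u(t)|_{a_0+1}\le\delta/2$, and any two of them satisfy $\sup_{[0,T]}\|u-u'\|\ge1/T$.*

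*Proof of Theorem 2.* For $N\in\mathbb N$, the substitution $u(t,x)=Nv(N^2t,Nx)$ leads to an equation (1.1) for $v$ with coefficients $\Phi$ and $N^2\Psi$. Also $|u|_a=N|v|_{Na}$. Since $a$ is arbitrary, we may assume the hypothesis of Proposition 2. Take $a_0\ge a$.

Start from the family of Proposition 2, of length $T_0$, and iterate Proposition 1. We obtain families $\mathcal F_n$ of lengths $T_n$, with $T_{n+1}\ge T_n^B$. For small $\delta$ the total loss of width is less than $1$, and the corrections add up to at most $2T_0^{-2}$. So the iteration never stops, and all arcs satisfy $|u|_{a_0}\le\delta$.

Different words differ in some block, so the members of $\mathcal F_n$ are separated by at least $T_0^{-1}-4T_0^{-2}$. Finally,
$$
\frac{\log\#\mathcal F_n}{T_n}\ge c\delta^3-\sum_{l\ge0}T_l^{120b-1}\ge\frac{c\delta^3}2 .\qquad∎
$$

## 3. Renormalization and proof of Proposition 1

We first show how to confine the values of $\lambda$ for which $\Gamma_\lambda$ is very large.

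**Lemma 3.** *Let $Z$ be large, let $u$ be an arc of length $T$, and let $|\lambda_*|=1$ and $0<R,\beta\le1/100$. Assume that $T$, $\Gamma_{\lambda_*}(u)$, $R^{-1}$ and $\beta^{-1}$ are at most $\exp(Z^{1/10})$. Call a point $\lambda$ of the unit circle exceptional if $\Gamma_\lambda(u)>\exp(Z^4)$ and $\lambda$ is at distance at least $\beta$ from the multipliers. Let $\mathcal J$ satisfy one of the following conditions.*

*(a) $\mathcal J=\{|\lambda-\lambda_*|\le R\}$, and at most two indices with $Z^3<|k|\le Z^{70}$ satisfy $|\lambda_k-\lambda_*|\le10R$.*

*(b) Every solution of (2.1) with $\|H(0)\|=1$ and $\|H(2T)-\lambda H(0)\|\le e^{-Z}$ for some $\lambda\in\mathcal J$ satisfies $|[H,H]|\ge\exp(-Z^{1/10})$.*

*Then the exceptional points of $\mathcal J$ lie within $\beta$ of a set of at most $Z^4$ points.*

*Proof.* For $\lambda\in\mathbb C$, let $F(\lambda)$ map the incoming data of a solution on $[0,2T]$ to $H(2T)-\lambda H(0)$. This operator is affine in $\lambda$. By Lemma 1 it is uniformly bounded for $|\lambda|\le2$. For $|\lambda|=1$,
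$$
\|F(\lambda)^{-1}\|\le C\Gamma_\lambda,\qquad \Gamma_\lambda\le C\Gamma_{\lambda_*}^2\big(1+\|F(\lambda)^{-1}\|\big). \tag{3.1}
$$
For the second inequality, remove the error of a trial function by Lemma 1 at $\lambda_*$. Then bound the boundary values by means of $F(\lambda)^{-1}$, and the interior values by (2.3) at $\lambda_*$.

Remove in the same way the error of the function $E_k$ which defines $\lambda_k$, for $|k|>Z^3$. The correction is at most $\epsilon_k=C\Gamma_{\lambda_*}T\exp(-|k|^{1/13})$. The $\ell^2$ norm of $(\epsilon_k)$ is at most $\exp(-Z^{1/5})$ over $|k|>Z^3$, and at most $\exp(-Z^5)$ over $|k|>Z^{70}$. The incoming data $v_k$ of the corrected solutions satisfy
$$
F(\lambda)v_k=(\lambda_k-\lambda)P_k(0)+O(\epsilon_k). \tag{3.2}
$$
By (2.5), each of the systems $(v_k)$ and $(P_k(0))$, completed by the $f_k$ with $|k|\le Z^3$, is a Riesz basis with uniform constants. Let $G(\lambda)$ be the matrix of $F(\lambda)$ in these bases.

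*Case (a).* Let $G_1$ be the compression of $G$ to $|k|\le Z^{70}$. By (3.2), $G$ is within $C\exp(-Z^5)$ of a block triangular matrix with diagonal blocks $G_1$ and $\operatorname{diag}(\lambda_k-\lambda)_{|k|>Z^{70}}$. In particular $\|G_1(\lambda_*)^{-1}\|\le C\Gamma_{\lambda_*}$.

Consider the block of $G_1$ whose indices satisfy $|k|>Z^3$ and $|\lambda_k-\lambda_*|>10R$. On the disc $|\lambda-\lambda_*|\le8R$ its inverse has norm at most $1/R$. Its Schur complement $G_0$ is analytic there, has norm at most $C/R$, and has size at most $2Z^3+2$. Moreover $G_0(\lambda_*)^{-1}$ is a block of $G_1(\lambda_*)^{-1}$. With $M=CZ^{3.1}$, therefore,
$$
|\det G_0|\le e^M\ \text{ on the disc},\qquad|\det G_0(\lambda_*)|\ge e^{-M}.
$$
By Jensen's formula there are at most $CM$ zeros in the disc of radius $4R$. Divide by their Blaschke factors and apply Harnack's inequality. This gives $|\det G_0|\ge\beta^{CM}$ at the points of $\mathcal J$ at distance at least $\beta$ from these zeros.

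At such points, Cramer's rule and the Schur formula give $\|G_1^{-1}\|\le\exp(CZ^{3.2})$. If the point is also at distance at least $\beta$ from the multipliers, the triangular form gives a bound of the same type for $G^{-1}$. By (3.1) the point is not exceptional.

*Case (b).* By (3.1), at an exceptional point $\lambda\in\mathcal J$ there is a solution $H$ as in (b). Conservation of the form between $H$ and the corrected $E_k$ gives
$$
\Big(\sum_{|k|>Z^3}|[H(0),P_k(0)]|^2\Big)^{1/2}\le C\beta^{-1}\exp(-Z^{1/5}).
$$
So $H(0)$ lies within $C\beta^{-1}\exp(-Z^{1/5})$ of a fixed subspace of dimension $n=2\lfloor Z^3\rfloor$.

Suppose there are $n+1$ exceptional points at mutual distances at least $\beta$, with solutions $H_1,\dots,H_{n+1}$. Conservation of the form gives $|[H_j,H_l]|\le Ce^{-Z}/\beta$ for $j\ne l$. By (b), the matrix $([H_j,H_l])$ has an inverse of norm at most $2\exp(Z^{1/10})$. But it lies within $Cn\beta^{-1}\exp(-Z^{1/5})$ of a matrix of rank at most $n$. This is impossible for large $Z$. ∎

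For the rest of this section $\mathcal F$ is as in Proposition 1, and
$$
\Gamma_0=\exp(T^b),\quad r=\lceil T^{2b}\rceil,\quad Y=1/\log T,\quad K=\lceil T^{28b}\rceil,\quad \eta=\exp(-K^2).
$$
Then $K\ge D^4$. The functions $E_k$ and $P_k$, for $|k|>K$, now refer to this order $r$. The multipliers keep their earlier definition.

**Lemma 4.** *There is $\mathcal G\subset\mathcal F$, with $\#\mathcal G\ge\exp(-T^{120b})\#\mathcal F$, such that any two of its members satisfy the following.*

*(i) The values of $u,p_j,q_j$ $(j\le r)$ at $t=0$ differ by at most $\eta$ in $|\cdot|_{a'}$, and so do their values at $t=T$. The numbers $\int_0^T\nu_j$ $(j\le r)$ differ by at most $\eta$.*

*(ii) The scattering operators on $[0,T]$ differ by at most $Ce^{-r}$.*

*Proof.* The functions in (i) have norm at most $D^r$ in $|\cdot|_{a'+Y}$. To the required accuracy, each is determined by $CK^2\log T$ Fourier coefficients. Each coefficient needs at most $e^{CK^2}$ values, as does each integral. Thus $\mathcal F$ splits into at most $\exp(CrK^4\log T)$ classes satisfying (i). Keep a largest class and fix one member, with scattering operator $\mathcal S_0$.

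Let $\Pi$ be the orthogonal projection on the closed span of the incoming data of its $E_k$, $|k|>K$. By (2.5) these data form a Riesz basis of a subspace of codimension $2K$.

For each member of the class, Lemma 1 corrects $E_k$ to an exact solution at cost $C\Gamma_0T|k|^{-r/2}$. By (i), between two members the boundary values of $P_k$ differ by $O(\eta/|k|)$, and those of $\chi_k$ by $O(\eta)$. Hence the scattering operator $\mathcal S$ of any member satisfies $\|(\mathcal S_0^{-1}\mathcal S-1)\Pi\|\le e^{-r}$. By unitarity, also $\|\Pi(\mathcal S_0^{-1}\mathcal S-1)\|\le e^{-r}$.

It remains to specify the compression of $\mathcal S_0^{-1}\mathcal S$ to $\ker\Pi$ with accuracy $e^{-r}$. This takes at most $\exp(CK^2r)$ further classes. ∎

Fix $u_*\in\mathcal G$, with multipliers $\lambda_k$. Let $\mathcal B=\{\lambda:\Gamma_\lambda(u_*)>\Gamma_0\}$.

**Lemma 5.** *The set $\mathcal B$ has outer measure at most $Q^{-5}$. There is a prime $L\in[Q,2Q]$ such that no $L$-th root of unity other than $1$ lies in $\mathcal B$, and*
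$$
|\lambda_k^L-\lambda_{k'}^L|\ge Q^{-2}\qquad\text{for }T^3<k<k'\le T^{70}. \tag{3.3}
$$

*Proof.* By (2.6), $\lambda_{\pm k}=e^{\mp2iTc_0}+O(Tk^{-2})$. Let $\ell\ge Q^{-10}$, and treat separately the indices below and above $(T/\ell)^{1/3}$. Then (R2) shows that $\mathcal B$ is covered by $C(T/\ell)^{1/3}+CT^4$ intervals of length $\ell$.

The choice $\ell=Q^{-10}$ gives the bound on the measure. The choice $\ell=Q^{-5/2}$ gives at most $Q^{9/10}$ intervals. Nontrivial roots of unity belonging to distinct primes in $[Q,2Q]$ are at distance at least $Q^{-2}$. So each of these intervals excludes at most one prime.

Let $\xi=\lambda_k/\lambda_{k'}$, with $k,k'$ as in (3.3). By (R3), $|c_2|(k^{-2}-k'^{-2})\ge T^{-2}k^{-3}$, which dominates the remainder $O(k^{-4})$ in (2.6). Since also $T|\mu_k-\mu_{k'}|\le CT^{-5}$, we have $|\xi-1|\ge T^{-212}$. If (3.3) failed for this pair and for two primes, Bézout's identity would give $|\xi-1|\le4/Q$. So each pair also excludes at most one prime.

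By Chebyshev's bound there are at least $cQ/\log Q$ primes in $[Q,2Q]$. This exceeds $Q^{9/10}+T^{140}$. ∎

Given $(u_0,\dots,u_{L-1})\in\mathcal G^L$, define $U(t)=u_l(t)$ for $lT<t<(l+1)T$. Extend $U$ by $U(-t)=\overline{U(t)}$ and with period $2LT$. Between consecutive multiples of $T$ it agrees with a member of $\mathcal G$, and its jumps are at most $\eta$ in $A_{a'}$. Put $\mathcal B'=\{\lambda^L:\lambda\in\mathcal B\}$, a set of outer measure at most $2Q^{-4}$.

**Lemma 6.** *With respect to the length $LT$, we have $\Gamma(U)\le C\Gamma_0^3$, and $\Gamma_\lambda(U)\le C\Gamma_0^3$ for $\lambda\notin\mathcal B'$.*

*Proof.* First take $U=u_*$. Extend a trial function on $[0,2LT]$ by $H(t+2LT)=\lambda H(t)$, so that its boundary term becomes a jump. Decompose it as
$$
H=\sum_{\xi^L=\lambda}H_\xi,\qquad H_\xi(t)=\frac1L\sum_{j=0}^{L-1}\xi^{-j}H(t+2jT).
$$
Applying (2.3) to each $H_\xi$ gives the constant $C\Gamma_0$ when $\lambda\notin\mathcal B'$.

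For (2.2), first extend $H$ by the reflection symmetry, and then decompose with $\lambda=1$. The components with $\xi\neq1$ are controlled by Lemma 5. The component $H_1$ is symmetric and has period $2T$, so it is controlled by (R1). The constant is again $C\Gamma_0$.

Now let $U$ be general, and let $d$ be the sum of $d(H)$ and the relevant boundary terms. On each interval of length $T$, remove the interior error by Lemma 1 and (R1). We obtain $H'$, within $\Gamma_0d$ of $H$, which is exact on each interval. Its jumps and boundary terms add up to at most $C\Gamma_0d$. Let $M$ be the largest norm of its one-sided values at multiples of $T$.

On each interval, replace $H'$ by the solution for $u_*$ with the same incoming data. Lemma 4(ii) holds also on the reflected intervals, by symmetry. So the one-sided values change by at most $Ce^{-r}M$. The case already treated gives
$$
M\le C\Gamma_0(\Gamma_0d+Le^{-r}M),
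$$
whence $M\le C\Gamma_0^2d$. By (R1) on each interval, $\sup\|H'\|\le C\Gamma_0M$. ∎

**Lemma 7.** *Let $H$ be a trial function for $U$ with $h=g$ at $t=0,LT$. Suppose its error has size $d$ when measured in $|\cdot|_{a'}$. Then $\sup_t|H(t)|_{a'}\le e^{CK}d$.*

*Proof.* For large $n$ put $w_k=\min\{e^{a'|k|},n/(1+|k|)\}$ and $|v|_w=\sum w_k|\hat v_k|$. Since $w_{k+j}\le e^{a'|j|}w_k$, we have $|pv|_w\le|p|_{a'}|v|_w$. Also $M=\sup_t|H|_w$ is finite, since $H$ is bounded in $L^2$.

Define $P_k$ and $\nu_j$ piecewise along $U$, keeping $\chi_k$ continuous. By Lemma 4(i) the jumps of $p_j,q_j$ are at most $\eta$. Moreover $L(TK^{-r/2}+\eta)\le e^{-r}$. Therefore $|\chi_k|\asymp1$ and $d(E_k)\le Ce^{-r}$ on $[0,LT]$.

Let $\Delta_k$ be the total variation of $[H,E_k]$ on $[0,LT]$. It is produced only by the errors of $H$ and $E_k$. Lemma 2 and the product inequality give
$$
\sum_{|k|>K}w_k\Delta_k\le C(d+e^{-r}M). \tag{3.4}
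$$

Recall that $P_k$ is real at both endpoints. Thus $E_k+E_{-k}$ satisfies $h=g$ at $t=0$, and violates this condition at $t=LT$ by at most $C|\operatorname{Im}\chi_k(LT)|$. Lemma 6 then forces
$$
|\operatorname{Im}\chi_k(LT)|\ge c\Gamma_0^{-3}.
$$
At both endpoints we also have $[H,P_k]=-[H,P_{-k}]$. Comparing these two identities gives
$$
|\operatorname{Im}\chi_k(LT)|\,|[H(0),P_k(0)]|\le C(\Delta_k+\Delta_{-k}).
$$
Consequently $\sup_t|[H,P_{\pm k}]|\le C\Gamma_0^3(\Delta_k+\Delta_{-k})$.

By Lemma 2, $\sum_{|k|>K}w_k|[H,P_k-f_k]|\le C(D/K)M$. The modes $|k|\le K$ are controlled by Lemma 6. Together with (3.4), this yields
$$
M\le e^{CK}\Gamma_0^3d+C(\Gamma_0^3e^{-r}+D/K)M .
$$
Absorb the last term and let $n\to\infty$. ∎

*Proof of Proposition 1.* We seek $u=U+h$, where $h$ is real at $t=0,LT$ and has jumps opposite to those of $U$. Then $(h,\bar h)$ must solve (2.1) with a forcing of size $O(|h|_{a'}^2)$. Lemmas 1, 6 and 7 solve the linear problem, and by uniqueness the relation $g=\bar h$ is preserved. Since $e^{CK}LT\eta^{1/2}$ is small, the contraction principle applies in the ball $\sup_t|h|_{a'}\le\eta^{1/2}$. It gives an arc $u$ within $\eta^{1/2}\le T^{-2}$ of $U$.

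It remains to check regularity. The coefficients of (2.1) have changed by $O(\eta^{1/2})$, so the bounds of Lemma 6 persist for $u$. This gives (R1). By Lemma 4(i), $c_j(u)=c_j(u_*)+O_j(\eta^{1/2})$ for each fixed $j$. This gives (R3).

By (2.6) with $J=2B$, the multipliers of $u$ with $|k|>T^3$ equal $\lambda_k^L+o(Q^{-3})$. Cover the unit circle by $CQ^3$ discs of radius $R=Q^{-3}$, centred at points of the circle outside $\mathcal B'$. By (3.3), each disc satisfies condition (a) of Lemma 3 for the arc $u$, with $Z=T$ and $\beta=(LT)^{-10B}$.

Thus $\Gamma_\lambda(u)\le\exp(T^4)\le\exp((LT)^b)$, except within $\beta$ of the multipliers and of at most $CQ^3T^4\le(LT)^4$ other points. This is (R2). ∎

## 4. Resonant wave packets and proof of Proposition 2

In this section $a=a_0+1$. In the coordinates $u=\sum_{k\ge1}u_ke_k$, equation (1.1) reads $i\dot u_k=\partial\mathcal H/\partial\bar u_k$, where
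$$
\mathcal H=\sum k^2|u_k|^2+\tfrac12\Phi\langle|u|^4\rangle+\tfrac13\Psi\langle|u|^6\rangle+\cdots .
$$
We perform the usual two steps of resonant Birkhoff normal form (compare [17, 3]). The time-one maps of a quartic and a sextic Hamiltonian give an analytic symplectic change of variables $u=\mathcal T(z)=z+O(|z|_a^3)$ near zero in $A_a$, with
$$
\mathcal H\circ\mathcal T=\sum k^2|z_k|^2+\frac\Phi4\Big(4\big(\textstyle\sum|z_k|^2\big)^2-\sum|z_k|^4\Big)+\mathcal Z_6+\mathcal R. \tag{4.1}
$$
Here $\mathcal Z_6$ is the resonant part of $\frac13\Psi\langle|z|^6\rangle$, plus $\Phi^2$ times a resonant polynomial with real coefficients which does not depend on $\varphi$. The vector field of $\mathcal R$ is $O(|z|_a^7)$. The generating Hamiltonians have imaginary coefficients, so $\mathcal T$ commutes with complex conjugation.

All divisors in these two steps are nonzero integers. In the exponential basis, the generating Hamiltonians therefore have bounded coefficients and conserve momentum. By Young's inequality, the differentials of their vector fields extend to $L^2$ and depend analytically on $z\in A_a$. This property passes to their flows and to the nonlinear terms of (4.1). In particular, as operators on $L^2$, $D\mathcal T-1=O(|z|_a^2)$ and the differential of the remainder field is $O(|z|_a^6)$.

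Take
$$
\mathcal M=\{1,3,5,15,25\}.
$$
The corresponding numbers $(k^2-1)/8$ are $0,1,3,28,78$. The only coincidences among sums of three of them are
$$
0+0+3=1+1+1,\qquad3+3+78=28+28+28.
$$
So on $\mathcal M$ the only angle-dependent monomials of $\mathcal Z_6$ are $z_1^2z_5\bar z_3^3$, $z_5^2z_{25}\bar z_{15}^3$ and their conjugates. They correspond to the vectors
$$
\ell^1=(2,-3,1,0,0),\qquad\ell^2=(0,0,2,-3,1).
$$
Since $\langle e_1^2e_5e_3^3\rangle=\langle e_5^2e_{25}e_{15}^3\rangle=-3/4$, both coefficients are $-3\Psi/4+O(\Phi^2)$. They are nonzero under the hypothesis of Proposition 2.

Choose the actions $I=(1,1,1,1-y,1-3y)$, so that $\ell^1\cdot I=\ell^2\cdot I=0$. Here $y=19n_1/n_2\in(0,1/3)$, with integers $n_1,n_2$ and $19\nmid n_2$. Such numbers are dense in $(0,1/3)$. Set
$$
\Omega_\infty=4\sum I_k=20-16y,\qquad \Omega_k=\Omega_\infty-I_k\in\frac{19}{n_2}\mathbb Z\quad(k\in\mathcal M).
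$$
Introduce the slow time $s=\varepsilon^3t$ and the variables
$$
z_k=\varepsilon\sqrt{I_k+\varepsilon\tau_k}\;e^{-i(k^2+\Phi\varepsilon^2\Omega_k/2)t-i\vartheta_k}\quad(k\in\mathcal M),\qquad z_k=\varepsilon^{3/2}w_k\quad(k\notin\mathcal M). \tag{4.2}
$$
For bounded $\tau$ and $w$, the equations become
$$
\begin{aligned}
\tau'&=-\partial_\vartheta\mathcal K+O(\varepsilon^{1/2}),\qquad
\vartheta'=\partial_\tau\mathcal K+O(|w|_a^2)+O(\varepsilon^{1/2}),\\
iw'&=\Big(-\varepsilon^{-3}\partial_x^2+\frac{\Phi\Omega_\infty}{2\varepsilon}+2\Phi\sum\tau_k\Big)w+O(|w|_a^3)+O(\varepsilon^{1/2}),
\end{aligned} \tag{4.3}
$$
where
$$
\mathcal K=\frac\Phi4\Big(4\big(\textstyle\sum\tau_k\big)^2-\sum\tau_k^2\Big)+\gamma_1\cos(\ell^1\cdot\vartheta)+\gamma_2\cos(\ell^2\cdot\vartheta).
$$
The terms $O(|w|_a^2)$ and $O(|w|_a^3)$ are polynomials coming from the quartic part of (4.1). The terms $O(\varepsilon^{1/2})$ have differentials of the same size, both in $A_a$ and in $L^2$. The constant $\gamma_1\ne0$ does not depend on $y$, while $\gamma_2\neq0$ tends to zero as $y\to1/3$.

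**Lemma 8.** *Fix $y$ close enough to $1/3$. For every large $n$ there are $S\asymp n$ and at least $2^{n/2}$ orbits of $\mathcal K$, each with a time $S'$ satisfying $|S'-S|\le Cn2^{-n/2}$, such that:*

*(i) $|\tau|\le C$, $\sum\tau_k=0$, and $\vartheta(0),\vartheta(S')\in\pi\mathbb Z^5$;*

*(ii) any two orbits are at distance at least $c$, with angles taken modulo $2\pi$, at some time in $[0,S/2]$;*

*(iii) the variational equation satisfies, with constant $CS^2$, the analogue of (2.2) on $[0,S']$ with boundary term $|\delta\vartheta(0)|+|\delta\vartheta(S')|$, and the analogue of (2.3) on $[0,2S']$ for $|\lambda-1|\ge1/200$.*

*Proof.* The quadratic form in $\mathcal K$ is nondegenerate, and $\ell^1,\ell^2$ are eigenvectors of it. So the system is the product of a nondegenerate free motion, which we take at rest, and a system in the variables $\theta_j=\ell^j\cdot\vartheta$ and $\tau=x_1\ell^1+x_2\ell^2$.

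We have $|\ell^j|^2=14$ and $\ell^1\cdot\ell^2=2$. After constant rescalings, and shifts of the angles by $\pi$ if needed, the second system has Hamiltonian
$$
\tfrac12p^2+\cos\theta_1-1+\tfrac12(1-\kappa^2)x_2^2+\gamma\cos\theta_2,
$$
where $p=x_1+\kappa x_2$, $\kappa=1/7$ and $\gamma=|\gamma_2/\gamma_1|$. It is reversible under $\theta\mapsto-\theta$.

*A transverse homoclinic orbit.* For $\gamma=0$, the orbit $p=\theta_1=0$, $\theta_2=\omega s$, with $\omega>0$, is hyperbolic in its energy level. Its period varies strictly monotonically with the energy. It has the homoclinic orbits
$$
\theta_1=4\arctan e^s,\qquad\theta_2=\kappa\theta_1+\omega s+\alpha.
$$
By Melnikov's criterion [15], a simple zero of the first-order variation of $\frac12p^2+\cos\theta_1$ along these orbits gives a transverse homoclinic orbit for all small $\gamma>0$. This variation is
$$
\kappa\operatorname{Im}\Big(e^{i\alpha}\int_{\mathbb R}\theta_1'\,e^{i\kappa\theta_1+i\omega s}\,ds\Big).
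$$
At $\omega=0$ the integral equals $(e^{2\pi i\kappa}-1)/(i\kappa)\ne0$. Fix a small $\omega>0$ for which it is still nonzero, and then take $\gamma$ small.

For energies $E$ in a small interval $[E_1,E_2]$, the return map $f$ to $\theta_2=0$ is now reversible. It has a symmetric hyperbolic fixed point $o$ and a transverse homoclinic point $q$. The flow period $\Pi_o(E)$ of $o$ satisfies $\Pi_o(E_1)\ne\Pi_o(E_2)$.

*Symmetric periodic orbits.* The point $o$, the orbit of $q$ and its mirror image form a hyperbolic set. We use the shadowing lemma [16]: a pseudo-orbit in this set with small jumps is shadowed by a unique orbit, at a distance proportional to the jumps. All these orbits lie in one compact hyperbolic set, uniformly in $E$.

Fix a large $N$. To a word in $\{0,1\}^n$ associate a sequence which begins and ends with $o$ and has, in between, one block of $2N$ points for each letter. The block is $o,\dots,o$ for the letter $0$, and $f^{-N}q,\dots,f^{N-1}q$ for the letter $1$. Reflection at both ends makes this a periodic pseudo-orbit with jumps $O(e^{-cN})$.

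By uniqueness its shadow is periodic and symmetric, so it starts at a point with $\theta\in\pi\mathbb Z^2$. Its flow period is a smooth function
$$
\Pi(E)=(4Nn+2)\Pi_o(E)+O(n),
$$
with a remainder uniform in $N$. For large $N$, the mean value theorem gives an energy with $|\Pi'(E)|\ge1$. Choose such an energy for each word, and put $S'=96\Pi(E)$.

During the time $S'$, $\theta$ advances by an element of $192\pi\mathbb Z^2$. The Gram determinant of $\ell^1,\ell^2$ is $192$, so $\vartheta$ advances by an element of $\pi\mathbb Z^5$. The map $(\ell^1,\ell^2):\mathbb Z^5\to\mathbb Z^2$ is onto, so we can take $\vartheta(0)\in\pi\mathbb Z^5$. This gives (i).

Two orbits which stay close cross the section at nearby points, and therefore have the same word. This gives (ii). All the times $S'$ are comparable with $n$, so at least $2^{n/2}$ of them lie in an interval of length $Cn2^{-n/2}$.

*The variational equation.* It splits, with uniformly bounded projections, into the free part, a hyperbolic part, and a centre plane symplectically orthogonal to both. The hyperbolic part has an exponential dichotomy. This gives both estimates for it, the first one after reflection.

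On the centre plane, use as a frame the Hamiltonian vector field and the orthogonal vector on which the differential of the energy equals $1$. In the corresponding coordinates the equation is
$$
\alpha_1'=\psi(s)\alpha_2,\qquad\alpha_2'=0.
$$
Here $\psi$ is bounded and $\int_0^{S'}\psi=-96\Pi'(E)$. The splitting respects the reversibility, and the boundary condition on this plane is $\alpha_1=0$. Direct integration gives both estimates with constant $CS^2$. The free part is treated in the same way. ∎

*Proof of Proposition 2.* Choose an integer $j\asymp S^{101}$ not divisible by $19$, and put $X=4\pi n_2j/(19|\Phi|)$. Let $T\in2\pi\mathbb N$ be nearest to $X^3/S^2$, and define $\varepsilon$ by $\varepsilon^2T=X$. Then
$$
\varepsilon\asymp S^{-100},\qquad T\asymp S^{301},\qquad\varepsilon^3T=S+O(S/T).
$$
Given a small $\delta$, we choose $n$ so that $\varepsilon$ is comparable with a small fixed multiple of $\delta$.

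The explicit phases in (4.2) are multiples of $2\pi$ at $t=T$. Hence $u$ is real at $t=0,T$ when $\vartheta\in\pi\mathbb Z^5$ and $w$ is real. Since $\Omega_\infty=\Omega_1+1$, the linear flow of $w$ over $[0,T]$, when $\sum\tau_k=0$, is multiplication by
$$
\zeta=\exp(-i\Phi\varepsilon^2T\Omega_\infty/2),
$$
a primitive nineteenth root of unity.

*Existence.* Take an orbit of Lemma 8, reparametrized linearly to have length $\varepsilon^3T$, together with $w=0$. It solves (4.3) up to $O(S^{-50})$.

Call *reference system* the product of its variational equation and the linear equation for $w$. By Lemma 8(iii), and because $\zeta\notin\mathbb R$, the reference problem with real boundary values has an inverse of norm at most $CS^2$. This holds both in $A_a$ and in $L^2$. The contraction principle gives an exact solution of (4.3), with real boundary values, within $CS^{-47}$ of the approximate one.

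We obtain at least $2^{n/2}$ arcs, of size $O(\varepsilon)$, separated by at least $c\varepsilon^2\ge1/T$. Since $n\asymp\delta^3T$ and $T^{120b}=o(n)$, their number is as required.

*Condition (R1).* In the variables (4.2), the coefficients of the linearized equation differ from those of the reference system by $O(S^{-46})$ in $L^1$ over a period. The reference estimates therefore persist. Returning to $u$ costs a fixed power of $\varepsilon^{-1}$. So $\Gamma(u)\le T^C$, and also $\Gamma_\lambda(u)\le T^C$ whenever $\lambda$ is at distance at least $1/200$ from $1$, $\zeta^2$ and $\zeta^{-2}$. These three points have mutual distances greater than $0.3$.

*Condition (R2).* We apply Lemma 3 with $Z=T^{b/4}$, $\beta=Q^{-10}$ and $R=1/100$, and with $\lambda_*$ at distance $1/200$ from $1$. Along the arc $\sum\tau_k=O(S^{-47})$, so (2.7) gives
$$
Tc_0=\Phi\varepsilon^2T\Omega_\infty/2+o(1).
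$$
Since $Tm^2=O(T\varepsilon^4)=o(1)$, formula (2.6) shows that $\lambda_{\pm k}=\zeta^{\pm2}+o(1)$, uniformly in $k$. Thus case (a) applies, and it covers the remaining points near $1$.

Next let $|\lambda-\zeta^2|\le1/200$, and let $H$ be a solution as in case (b). In the complexified variables (4.2) it has components $(\delta\tau,\delta\vartheta)$, $\delta w$ and $\delta\bar w$. Let $M$ be its maximal norm in these variables.

At this $\lambda$ the reference estimates hold for $(\delta\tau,\delta\vartheta)$ and for $\delta\bar w$. These components are therefore $O(S^{-44}M)$, and $\delta w$ attains the size $(1+o(1))M$. The form $[\cdot,\cdot]$ is a constant multiple of the sesquilinear extension of the symplectic form. The map $\mathcal T$ preserves the symplectic form, and (4.2) multiplies it by $\varepsilon^3$. Since $\|H(0)\|\le C\varepsilon M$, we obtain
$$
|[H,H]|\ge c\varepsilon^3M^2\ge c\varepsilon\|H(0)\|^2 .
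$$
So case (b) applies near $\zeta^2$, and in the same way near $\zeta^{-2}$. This proves (R2), with at most $3T^b$ additional points.

*Condition (R3).* By (2.7), $c_2$ is the time average of
$$
\Phi^2\big(\tfrac12\langle|u|^4\rangle-\langle|u|^2\rangle^2\big)+O(\varepsilon^6).
$$
On each time interval of length $2\pi$, $u$ is within $o(\varepsilon)$ of a linear solution supported on $\mathcal M$ with actions $\varepsilon^2I$. Hence the average of $\langle|u|^4\rangle$ is $\varepsilon^4\big(2(\sum I_k)^2-\frac12\sum I_k^2+o(1)\big)$, and
$$
c_2=-\tfrac14\Phi^2\varepsilon^4\Big(\sum I_k^2+o(1)\Big).
$$
As $T\ge\varepsilon^{-3}$, we have $|c_2|\ge T^{-2}$. The arcs are regular. This completes the proof of Proposition 2, and with it the proofs of Theorems 1 and 2. ∎
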